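\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\as}{\operatorname{as}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{\bf The Exact Risk of Least Squares in Multivariate Convex Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic risk, including its leading constant, of the unrestricted least squares estimator of a convex function $f$. The design points are drawn uniformly from a convex body $\Omega\subset\R^d$, the loss is the mean squared error at these points, and neither $f$ nor $\Omega$ is assumed to be smooth. On a polytope with $d\le3$, the leading term is a universal constant times $\sigma^{8/(d+4)}n^{-4/(d+4)}\int(\det D^2f)^{2/(d+4)}$. On an arbitrary convex body with $d\ge3$, the leading term is a universal constant times $\sigma^2n^{-2/(d+1)}$ times the affine surface area of $\Omega$, whatever $f$ may be. In the plane the two terms have the same order, and they add. Earlier risk bounds for this estimator with $d\ge2$ carried logarithmic factors and were confined to grids in polytopes. We also prove finite sample bounds, which remain valid under model misspecification.
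\end{abstract}

\section{Introduction}

This paper is about estimating a convex function of $d$ variables from noisy values. Let $\Omega\subset\R^d$ be a convex body, scaled to have volume one, and let $f:\Omega\to\R$ be continuous and convex. We observe
\begin{equation}\label{model}
y_i=f(X_i)+\sigma z_i,\qquad 1\le i\le n,
\end{equation}
where the $X_i$ are uniform on $\Omega$, the $z_i$ are standard normal, all of these are independent, and $\sigma>0$. Concave regression is the same problem with the signs reversed. The vector $\theta^*=(f(X_1),\dots,f(X_n))$ lies almost surely in the polyhedral cone
\[
K_n=\{(g(X_1),\dots,g(X_n)):\ g:\R^d\to\R\text{ is convex}\}.
\]
The least squares estimator (LSE), its loss and its risk are
\[
\hat\theta=\mathop{\rm arg\,min}_{\theta\in K_n}\|y-\theta\|^2,\qquad
\ell_n=\frac1n\|\hat\theta-\theta^*\|^2,\qquad R_n=\E\,\ell_n .
\]
No bound is imposed on the values or slopes of the fitted function, so the estimator has no tuning parameter.

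The estimator goes back to \citet{Hildreth}. For $d=1$, its pointwise rate and limit law were found by \citet{Mammen} and \citet{GJW}. For equally spaced design points, \citet{GS} bounded the risk by $n^{-4/5}\log n$. \citet{Chat16} removed the logarithm, proving that
\begin{equation}\label{chat}
R_n\le C\sigma^{8/5}(V+\sigma)^{2/5}n^{-4/5}+2\sigma^2/n,
\end{equation}
where $V$ is the range of $\theta^*$ after its affine part is removed. Sharp oracle inequalities are in \citet{Bellec}.

Less is known for $d\ge2$. Consistency is due to \citet{SS} and \citet{LG}. Most results on rates concern modified estimators that are given a bound on the function or its slopes \citep{BGS,HW,KDR}. \citet{HW} discovered that the domain matters. For bounded convex functions the minimax rate is $n^{-4/(d+4)}$ on a polytope and $n^{-2/(d+1)}$ on a ball, and \citet{KDR} showed that the bounded LSE attains the latter. The best result we know for the unrestricted LSE is that of \citet{KGGS}. When the design is a regular grid in a polytope, they prove
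\begin{equation}\label{kggs}
R_n\le Cn^{-4/(d+4)}(\log n)^{C}\qquad(d\le4),
\end{equation}
and they show that the LSE is suboptimal for $d\ge5$. They leave open both random designs and domains that are not polytopes.

The bounds \eqref{chat} and \eqref{kggs} raise the question of what the risk actually is, as a function of $f$ and $\Omega$. Our goal is to answer this to first order in the model \eqref{model}.

Section 2 states the results, discusses them and sketches the proof. Section 3 contains the proof. Section 4 treats misspecified models. Some facts from convex geometry are proved in the Appendix.

\section{Main Result}

By Alexandrov's theorem, a convex function has a second order Taylor expansion at almost every point. We write $D^2f$ for the Hessian in this sense, and $\mathcal K$ for the corresponding Gauss curvature of $\partial\Omega$. Define
\[
A(f)=\int_\Omega(\det D^2f)^{2/(d+4)}\,dx,\qquad
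\as(\Omega)=\int_{\partial\Omega}\mathcal K^{1/(d+1)}\,dS .
\]
The second quantity is the affine surface area of $\Omega$. It vanishes for polytopes. Throughout the paper we distinguish three cases:
\begin{itemize}
\item[(a)] $d\le3$ and $\Omega$ is a polytope;
\item[(b)] $d=2$, $\Omega$ is any convex body, and $f$ is Lipschitz;
\item[(c)] $d\ge3$ and $\Omega$ is any convex body.
\end{itemize}

\begin{theorem}\label{main}
There are constants $\kappa_1,\kappa_2,\kappa_3\in(0,\infty)$ and $c_2,c_3,\ldots\in(0,\infty)$, depending only on the dimension, such that as $n\to\infty$,
\begin{align*}
n^{4/(d+4)}\,\ell_n&\to\kappa_d\,\sigma^{8/(d+4)}A(f)&&\text{in case (a)},\\
n^{2/3}\,\ell_n&\to\kappa_2\,\sigma^{4/3}A(f)+c_2\,\sigma^2\as(\Omega)&&\text{in case (b)},\\
n^{2/(d+1)}\,\ell_n&\to c_d\,\sigma^2\as(\Omega)&&\text{in case (c)}.
\end{align*}
The limits are finite and the convergence holds in $L^1$. In particular, the same limits hold for $R_n$.
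\end{theorem}

The proof also gives bounds for every sample size. Let $V(f)$ be the distance from $f$ to the affine functions in the supremum norm on $\Omega$.

\begin{theorem}\label{finite}
There is a constant $C$, depending only on $\Omega$, such that for all $n\ge2$,
\begin{align*}
R_n&\le C\big\{\sigma^{8/(d+4)}V(f)^{2d/(d+4)}n^{-4/(d+4)}+\sigma^2(\log n)^d/n\big\}&&\text{in case (a)},\\
R_n&\le C\big\{\sigma^{4/3}\Lip(f)^{2/3}+\sigma^2\big\}\,n^{-2/3}&&\text{in case (b)},\\
R_n&\le C\sigma\{V(f)+\sigma\}\,n^{-2/(d+1)}&&\text{in case (c)}.
\end{align*}
\end{theorem}

On a polytope with $d\le3$, the leading term therefore has no logarithmic factor, and its constant is identified for every convex function. The rate $n^{-4/(d+4)}$ is exact precisely when $\det D^2f>0$ on a set of positive measure. The risk is of smaller order for all other functions, including those that are piecewise affine and those that are constant in some direction.

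On a curved domain with $d\ge3$ the behavior is quite different. The leading term does not involve $f$, and it comes from a thin layer next to the boundary. The expected number of vertices of the convex hull of $X_1,\dots,X_n$ is asymptotically a constant times $\as(\Omega)n^{(d-1)/(d+1)}$ \citep{Schutt}. So when $\as(\Omega)>0$, the total squared error is asymptotically a universal multiple of $\sigma^2$ times that number. By the affine isoperimetric inequality, ellipsoids are the worst domains. On any domain with $\as(\Omega)>0$, and at every $f$, the LSE is slower than the rate $n^{-4/(d+4)}$ that is attainable for Lipschitz convex functions. This loss of efficiency starts at $d=3$. The plane is the critical dimension, where the curvatures of the function and of the domain both enter the limit.

The proof relates the risk to the degrees of freedom $\mathrm{df}=\sigma^{-1}\E\langle z,\hat\theta-\theta^*\rangle$ of \citet{MW}:
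\begin{equation}\label{df}
\frac{nR_n}{\sigma^2\,\mathrm{df}}\to
\begin{cases}(4-d)/4&\text{in case (a), if }A(f)>0,\\ 1&\text{in case (c), if }\as(\Omega)>0.\end{cases}
\end{equation}

We should be clear about what is not proved. The constants are defined by variational problems in Section~\ref{sec:limit}, and we have no closed form for them. For polytopes with $d\ge4$, Theorem~\ref{main} only says that $R_n=o(n^{-2/(d+1)})$. Finally, as in \eqref{chat} and \eqref{kggs}, the loss is measured at the design points. The population risk of the unrestricted LSE can be infinite \citep{BGS}.

\subsection{Proof Sketch for Theorem~\ref{main}}

We first study the optimal value
\[
F_n(\sigma)=\sup_{\theta\in K_n}\Big\{\sigma\langle z,\theta-\theta^*\rangle-\tfrac12\|\theta-\theta^*\|^2\Big\}.
\]
The use of this quantity to study least squares is due to \citet{Chat14}. It is convex in $\sigma$, and the loss can be recovered from its value and its derivative. Since derivatives of convex functions converge when the functions do, it is enough to find the limit of $F_n$.

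Unlike the loss, $F_n$ behaves well when the domain is cut into blocks. Dropping the convexity constraints between blocks gives an upper bound. Allowing only perturbations of $f$ that are supported in single blocks gives a lower bound. Comparisons of this kind are familiar in stochastic homogenization \citep{DM}. We use cubes of side $Ln^{-1/(d+4)}$ in the interior, where the data look like a quadratic observed in white noise. At the boundary we use blocks of width $Ln^{-1/(d+1)}$, where the design looks like a Poisson process above a paraboloid, as in the theory of random polytopes \citep{CSY}.

The crux is Lemma~\ref{upper}, which shows that the two bounds agree as $L\to\infty$. It turns the unconstrained optimizer of a block into one supported in the block. In the interior we multiply by a cutoff and shrink slightly to restore convexity, which works because $d<4$. At the boundary we rebuild the optimizer from those of its supporting hyperplanes that cut off small caps.

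It remains to control the part of $\Omega$ not covered by good blocks, without losing a logarithm. For this we cover $\Omega$ by ellipsoids modelled on Macbeath regions, following \citet{BL}. The noise in each ellipsoid is charged to the squared error in a larger one. As with the truncation in \citet{Chat16}, we give up a fraction of the quadratic term, and in return we only need the entropy of bounded convex functions.

\section{Proof of Main Result}

\subsection{Proof of Theorems~\ref{main} and~\ref{finite}}

For a function $u$ and a Borel set $S$, write $\langle z,u\rangle_S=\sum_{X_i\in S}z_iu(X_i)$ and $\|u\|_S^2=\sum_{X_i\in S}u(X_i)^2$. For $S\subset B\subset\Omega$ define
\[
G(S,B)=\sup_{g\text{ convex on }\Omega}\Big\{\langle z,g-f\rangle_S-\tfrac12\|g-f\|_B^2\Big\},\qquad G_n(f)=G(\Omega,\Omega).
\]
The supremum is attained, since it amounts to projecting onto a closed cone. It is unchanged if an affine function is added to $f$, and it does not decrease if a convex function is added to $f$.

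\begin{lemma}\label{split}
We have $0\le G(S,B)\le\frac12\sum_{X_i\in S}z_i^2$, and a maximizer $u=g-f$ satisfies $\|u\|_B^2\le2G(S,B)$. If $S$ is partitioned into sets $S_j\subset B_j\subset B$, and the numbers $\eta_j\in(0,1]$ satisfy $\sum_j\eta_j1_{B_j}\le1$, then
\[
G(S,B)\le\sum_j\eta_j^{-1}G(S_j,B_j).
\]
\end{lemma}

\begin{proof}
The first claim is immediate. If $u$ is feasible, so is $\eta u$ for $0\le\eta\le1$. At a maximizer this gives $\langle z,u\rangle_S\ge\|u\|_B^2$, which is the second claim. For the third, note that the objective is at most
$\sum_j\eta_j^{-1}\{\langle z,\eta_ju\rangle_{S_j}-\frac12\|\eta_ju\|_{B_j}^2\}$.
\end{proof}

Put $\alpha=(d-1)/(d+1)$. Let $a_n=n^{d/(d+4)}$ in case (a), and $a_n=n^\alpha$ in cases (b) and (c). The two formulas agree when $d=2$. Both theorems follow from the next proposition.

\begin{proposition}\label{key}
\textup{(i)} Up to a factor depending only on $\Omega$, the mean $\E G_n(f)$ is at most $(nV(f)^2)^{d/(d+4)}+(\log n)^d$ in case (a), $(\Lip(f)^{2/3}+1)a_n$ in case (b), and $(V(f)+1)a_n$ in case (c).

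\textup{(ii)} There are constants $\gamma_d,\gamma_d'\in(0,\infty)$ such that $G_n(f)/a_n$ converges in $L^1$ to the finite limit
\[
\Psi=\gamma_dA(f)+\gamma_d'\as(\Omega),
\]
where the second term is omitted in case (a) and the first in case (c).
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{finite}]
Let $\hat u=\hat\theta-\theta^*$. We have $F_n(\sigma)=\sigma^2G_n(f/\sigma)$, and the supremum is attained at $\hat\theta$. Lemma~\ref{split} gives $\|\hat u\|^2\le2F_n(\sigma)$, so Theorem~\ref{finite} follows from part (i).

By part (ii), for every $\sigma>0$,
\[
F_n(\sigma)/a_n\to\Phi(\sigma):=\gamma_dA(f)\sigma^{8/(d+4)}+\gamma_d'\as(\Omega)\sigma^2\quad\text{in }L^1,
\]
with the same convention on omitted terms. Using $\hat\theta$ as a competitor at the noise levels $\sigma\pm\eps$ gives
\[
\frac{F_n(\sigma)-F_n(\sigma-\eps)}{\eps}\le\langle z,\hat u\rangle\le\frac{F_n(\sigma+\eps)-F_n(\sigma)}{\eps}.
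\]
Letting $n\to\infty$ and then $\eps\to0$, we get $\langle z,\hat u\rangle/a_n\to\Phi'(\sigma)$ in $L^1$. Since $\|\hat u\|^2=2\sigma\langle z,\hat u\rangle-2F_n(\sigma)$, it follows that $\|\hat u\|^2/a_n\to2\sigma\Phi'(\sigma)-2\Phi(\sigma)$. This proves Theorem~\ref{main} and \eqref{df}, with
\[
\kappa_d=\frac{2(4-d)}{4+d}\,\gamma_d,\qquad c_d=2\gamma_d'.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{key}(i)}

We use one standard entropy bound. Let $\mathcal C$ be the class of convex functions on a fixed convex body in $\R^d$ that are bounded by one and have Lipschitz constant at most one. \citet{Bron} proved that its $\eps$-entropy in the supremum norm is at most $C\eps^{-d/2}$. By Dudley's entropy bound and Gaussian concentration, for any points $x_1,\dots,x_p$,
\begin{equation}\label{dud}
\Big\|\sup_{g\in\mathcal C}\Big|\sum_{i\le p} z_ig(x_i)\Big|\Big\|_{L^4}\le
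\begin{cases}C\sqrt p,&d\le3,\\ Cp^{1-2/d}\log(p+1),&d\ge4.\end{cases}
\end{equation}
For $d\le3$ and $\eps\le1$, the same argument gives
\begin{equation}\label{equi}
\Big\|\sup_{g,g'\in\mathcal C,\ \|g-g'\|_\infty\le\eps}\Big|\sum_{i\le p} z_i(g-g')(x_i)\Big|\Big\|_{L^4}\le C\sqrt p\,\eps^{1-d/4}.
\end{equation}
For $d\ge3$ put $\beta=(2d-3)/(2d+1)$, so that $1-2/d<\beta<\alpha$. For an ellipsoid $P$, let $8P$ be its dilate about its center.

\begin{lemma}\label{ell}
Let $P$ be an ellipsoid with $8P\subset\Omega$, and let $S\subset P$. Put $m=n|P|$, and let $\omega$ be the uniform distance on $8P$ from $f$ to the affine functions. With $C$ depending only on $d$,
\[
\|G(S,8P)\|_{L^2}\le
\begin{cases}C\{1+(m\omega^2)^{d/(d+4)}\},&d\le3,\\ C(1+\omega)(1+m)^\beta,&d\ge3.\end{cases}
\]
\end{lemma}

\begin{proof}
If $m\le1$, use the first bound of Lemma~\ref{split}. Otherwise, make $P$ the unit ball by an affine change of variables, and subtract an affine function so that $|f|\le\omega$ on $8P$.

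Take the finitely many balls that Lemma~\ref{rms} provides for $P$ inside the interior of $8P$. With probability at least $1-Ce^{-cm}$, each of them contains at least $cm$ design points and $8P$ contains at most $Cm$. By Lemma~\ref{split}, the complementary event contributes at most $C$ to the $L^2$ norm.

On the good event, the restriction of any convex $g$ to $P$ lies in $Cm^{-1/2}\|g\|_{8P}\,\mathcal C$. Put $\zeta=m^{-1/2}\sup_{g\in\mathcal C}|\langle z,g\rangle_S|$ and $u=g-f$. Then
\[
\langle z,u\rangle_S\le C\zeta\big(\|u\|_{8P}+\omega\sqrt m\big)+|\langle z,f\rangle_S|,
\]
and hence $G(S,8P)\le C\zeta^2+C\zeta\omega\sqrt m+|\langle z,f\rangle_S|$. For $d\ge4$ the lemma now follows from \eqref{dud}. For $d\le3$ we obtain
\begin{equation}\label{lin}
\|G(S,8P)\|_{L^2}\le C(1+\omega\sqrt m).
\end{equation}

To improve \eqref{lin}, fix an integer $J\ge1$. Cover $P$ by at most $CJ^d$ balls of radius $1/(8J)$, centered in $P$, whose $16$-fold dilates have bounded overlap. Let $\omega_1,\omega_2,\dots$ be the values of $\omega$ for these balls. The Laplacian $\Delta f$ is a positive measure, and Lemma~\ref{osc} gives
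\[
\sum_l\omega_l\le CJ^{d-2}\Delta f(3P)\le CJ^{d-2}\omega .
\]
The last step holds because $f$ has Lipschitz constant at most $C\omega$ on $4P$. Apply \eqref{lin} to each small ball and add the results by Lemma~\ref{split}. This gives the bound $C(J^d+J^{d/2-2}\omega\sqrt m)$. Now take $J=\lceil1+(m\omega^2)^{1/(d+4)}\rceil$. When $d=3$ the first bound of the lemma implies the second, since $\beta=3/7$.
\end{proof}

For $x\in\Omega$, let $\M(x)=(\Omega-x)\cap(x-\Omega)$ be the Macbeath region at $x$, translated to the origin, and let $\nu(x)=|\M(x)|$. Lemma~\ref{cover} gives ellipsoids $P_1,P_2,\dots$ that cover the interior of $\Omega$. Their dilates $8P_j\subset\Omega$ have bounded overlap, and $\nu\asymp|P_j|$ on $P_j$. Together with Lemma~\ref{wet}, this shows that for $t\le1$,
\begin{equation}\label{count}
\#\{j:t\le|P_j|\le2t\}\le\frac Ct\,|\{\nu\le Ct\}|\le
\begin{cases}C\log^{d-1}(e/t)&\text{for polytopes},\\ Ct^{-\alpha}&\text{for all }\Omega,\ d\ge2.\end{cases}
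\end{equation}
Let $\omega_j$ be the value of $\omega$ for $P_j$, and put $e_j=(|P_j|\omega_j^2)^{d/(d+4)}$.

\begin{lemma}\label{rest}
For every Borel set $S\subset\Omega$ and every $M\ge1$,
\[
\E G(S,\Omega)\le Cn\,|S\cap\{\nu\le M/n\}|+C\cdot
\begin{cases}
(\log n)^d+a_n\sum_{j:P_j\cap S\ne\emptyset}e_j&\text{in case (a)},\\
M^{-1/3}a_n+a_n\sum_{j:P_j\cap S\ne\emptyset}e_j&\text{in case (b)},\\
(1+V(f))M^{\beta-\alpha}a_n&\text{in case (c)}.
\end{cases}
\]
Moreover, $\sum_je_j\le CV(f)^{2d/(d+4)}$ in case (a), and $\sum_je_j\le C\Lip(f)^{2/3}$ in case (b).
\end{lemma}

\begin{proof}
Partition $S$ into $S\cap\{\nu\le M/n\}$ and subsets of those $P_j$ that meet $S$ and have $|P_j|\ge cM/n$. Apply Lemma~\ref{split} with equal weights $\eta_j=1/C$. For the first piece use the bound $\frac12\sum z_i^2$, and for the others use Lemma~\ref{ell}. Summing over dyadic values of $|P_j|$ with \eqref{count} gives the display. The bound on $\sum e_j$ in case (a) also follows from \eqref{count}.

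In case (b), consider the ellipses with $t\le|P_j|\le2t$ and diameter at least $r$. For such an ellipse with center $x_j$, the set $\M(x_j)$ has width at most $Ct/r$. So $x_j$ is within $Ct/r$ of $\partial\Omega$. The distance to $\partial\Omega$ is concave and nonnegative on $\Omega$, and $P_j$ is symmetric about $x_j$. Hence all of $P_j$ lies in a strip along $\partial\Omega$ of area at most $Ct/r$. By bounded overlap and \eqref{count}, there are at most $C\min(1/r,t^{-1/3})$ such ellipses. Summing over dyadic $r$ gives
\[
\sum_{t\le|P_j|\le2t}(\operatorname{diam}P_j)^{2/3}\le Ct^{-1/9}.
\]
Since $\omega_j\le C\Lip(f)\operatorname{diam}P_j$, these ellipses contribute at most $C\Lip(f)^{2/3}t^{2/9}$ to $\sum e_j$. This is summable over dyadic $t\le1$.
\end{proof}

Part (i) of the proposition follows by taking $S=\Omega$ and $M=1$, and using Lemma~\ref{wet} for the first term.

\subsection{Proof of Proposition~\ref{key}(ii)}\label{sec:limit}

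\paragraph{The constants.}
For a positive definite matrix $H$ write $q_H(x)=x^\top Hx/2$. Suppose first that $d\le3$, and let $B\subset\R^d$ be a parallelepiped. Let $\V(H,B)$ consist of the functions $v$ with compact support in the interior of $B$ for which $q_H+v$ is convex. This class is uniformly bounded and uniformly Lipschitz. With $W$ a white noise, put
\[
D(H,B)=\E\sup_{v\in\V(H,B)}\Big\{\int v\,dW-\frac12\int v^2\Big\}.
\]

Next let $d\ge2$, let $B\subset\R^{d-1}$ be a parallelepiped, and let $H$ have order $d-1$. Take a Poisson process $(\xi_i)$ of unit intensity on $\Pi_H=\{(x,s):s\ge q_H(x)\}$, with independent standard normal marks $z_i$. A \emph{cap function over $B$} is the maximum of $0$ and finitely many functions $b(\lambda(x)-s)$. Here $b>0$, $\lambda$ is affine, and $\{\lambda\ge q_H\}$ is a nonempty subset of the interior of $B$. Put
\[
D'(H,B)=\E\sup_{v\text{ cap function over }B}\ \sum_i\Big\{z_iv(\xi_i)-\frac12v(\xi_i)^2\Big\}.
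\]

Both quantities are invariant under translations of $B$. For $D'$ this follows by applying the volume preserving shears of $\Pi_H$. Both are superadditive in $B$, because competitors for disjoint subsets can be added. Define
\[
\gamma_d=\sup_B\frac{D(I,B)}{|B|},\qquad\gamma_d'=\sup_B\frac{D'(I,B)}{|B|}.
\]
Small multiples of a single nonzero competitor show that these numbers are positive. We will see below that they are finite.

The substitution $v(x)=a\tilde v(Tx)$, with $aT^\top T=H$ and $\det T=a^2$, shows that $D(H,B)=D(I,TB)$. Here $\det T=(\det H)^{2/(d+4)}$. The map $(x,s)\mapsto(Tx,as)$, with $T^\top T=aH$ and $a\det T=1$, shows that $D'(H,B)=D'(I,TB)$. Here $\det T=(\det H)^{1/(d+1)}$.

To treat the two problems together, we set
\begin{align*}
k&=d,&\mathcal D&=D,&\psi(H)&=\gamma_d(\det H)^{2/(d+4)}&&\text{in the interior},\\
k&=d-1,&\mathcal D&=D',&\psi(H)&=\gamma_d'(\det H)^{1/(d+1)}&&\text{at the boundary},
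\end{align*}
and $B_L=[-L/2,L/2]^k$. Apart from a rim of bounded width, $TB_L$ can be tiled by translates of any fixed parallelepiped. Superadditivity therefore gives
\begin{equation}\label{fek}
L^{-k}\mathcal D(H,B_L)\le\psi(H),\qquad L^{-k}\mathcal D(H,B_L)\to\psi(H)\quad(L\to\infty),
\end{equation}
uniformly on compact sets of positive definite matrices.

\paragraph{The blocks.}
Call a compact set $E$ \emph{regular} for a convex function if two conditions hold. First, the function has a second order expansion at each point of $E$, with remainder $o(|y|^2)$ uniformly on $E$. Second, its Hessian is continuous and positive definite on $E$. By the theorems of Alexandrov, Egorov and Lusin, regular sets exhaust in measure the set where the Hessian is nonsingular.

Fix an integer $L$ and numbers $\theta\in(0,1/2)$ and $M'\ge1$. Each block $B$ will have a matrix $H_B$ and a \emph{core} $B^\circ\subset B$. The matrices $H_B$ range over a compact set. To prove a limit statement uniformly over blocks, it therefore suffices to follow a sequence of blocks along which $H_B$ converges.

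\emph{Interior blocks} are used in cases (a) and (b). Fix a regular set $E$ for $f$ in the interior of $\Omega$, and put $N=n^{1/(d+4)}$. A block is a cube of the lattice of side $L/N$ that meets $E$, and $H_B$ is the value of $D^2f$ at some point of $B\cap E$. We put the origin at the center of $B$, multiply lengths by $N$ and multiply function values by $N^2$. The block becomes $B_L$, and its core is defined to be $(1-\theta)B_L$. After an affine function is subtracted, $f$ becomes a function $f_n$ with
\[
|f_n-q_{H_B}|\le\eps_n\quad\text{on }2B_L,
\]
where $0<\eps_n\to0$ uniformly over blocks. In these coordinates the objective is $W_n(u)-\frac12\mu_n(u^2)$, where
\[
W_n=N^{-2}\sum_iz_i\delta_{X_i},\qquad\mu_n=N^{-4}\sum_i\delta_{X_i}.
\]

The mean of $\mu_n$ is Lebesgue measure. Apply the central limit theorem and the law of large numbers on a finite net, and control the remainder by \eqref{equi}. If $H_B\to H$ and $B'$ is either $B_L$ or its core, we find that
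\begin{equation}\label{don}
\sup_{v\in\V(H_B,B')}\Big\{W_n(v)-\frac12\mu_n(v^2)\Big\}\ \longrightarrow\ \sup_{v\in\V(H,B')}\Big\{\int v\,dW-\frac12\int v^2\Big\}
\end{equation}
in law. Here we used that each of the two classes is contained in $1+o(1)$ times the other. The second moments are bounded by \eqref{dud}, so the means converge as well. For two distinct blocks the convergence is joint, with independent limits.

\emph{Boundary blocks} are used in cases (b) and (c). Fix finitely many charts in which $\partial\Omega$ is the graph $s=h(x)$ of a convex function, as in Lemma~\ref{wet}. In a chart, $\mathcal K^{1/(d+1)}dS=(\det D^2h)^{1/(d+1)}dx$. A \emph{patch} is the part of the graph over a closed cube. Fix finitely many disjoint patches. In the interior of the base of each one, fix a regular set $E'$ for $h$.

Put $\rho=n^{-1/(d+1)}$. Take a cube of the lattice of side $L\rho$ that meets $E'$. Let $x_B$ be its center, and let $H_B$ be the value of $D^2h$ at some point of $E'$ in the cube. Use the coordinates $(x',s')$ given by
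\[
x=x_B+\rho x',\qquad s=\ell(x)+\rho^2s'.
\]
The affine function $\ell$ is chosen so that $h$ becomes a function $h_n$ with $\sup_{B_L}|h_n-q_{H_B}|\to0$, uniformly over blocks. For $L^2>M'$, the block and its core are the parts of $\Omega$ where, respectively,
\[
x'\in B_L,\ \ s'\le\max_{B_L}q_{H_B}+L^2\qquad\text{and}\qquad x'\in(1-\theta)B_L,\ \ s'\le q_{H_B}(x')+M'.
\]
This change of coordinates multiplies volumes by $n$. So the sample in a block can be coupled to agree, with probability tending to one, with the Poisson process on the corresponding part of $\Pi_{H_B}$. The same holds jointly for two blocks, with independent Poisson processes. In particular a boundary block is asymptotically independent of any other block.

For large $n$, distinct blocks have disjoint interiors. There are at most $Ca_n/L^k$ blocks of each kind. Since the regular sets are compact,
\begin{equation}\label{riem}
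\frac1{a_n}\sum_BL^k\psi(H_B)\to\gamma_d\int_E(\det D^2f)^{2/(d+4)}+\gamma_d'\sum_{E'}\int_{E'}(\det D^2h)^{1/(d+1)}.
\end{equation}
The right side is at most $\Psi$, and $\Psi$ is its supremum over the choices of patches and regular sets.

\begin{lemma}\label{lower}
Let $\eps>0$. There are a constant $\Lambda$ and random variables $Y_B\in[0,\Lambda]$ such that $G_n(f)\ge\sum_BY_B$ for large $n$. Uniformly over blocks,
\[
\E Y_B\ge\mathcal D(H_B,(1-\theta)B_L)-\eps-o(1),\qquad\operatorname{Cov}(Y_B,Y_{B'})=o(1)\quad(B\ne B').
\]
\end{lemma}

\begin{proof}
Write $q=q_{H_B}$. For each block we describe a family of perturbations $u$ of $f$ that are supported in the block.

Consider an interior block. Fix a smooth function $\phi$ with $|\phi|\le1$ that equals $1$ near the core and equals $-1$ near $\partial B_L$ and outside $B_L$. For $v\in\V(H_B,(1-\theta)B_L)$, define
\[
g=\begin{cases}q+v+2\eps_n&\text{on the core},\\ \max(f_n,\,q+2\eps_n\phi)&\text{on the rest of }B_L,\\ f_n&\text{outside }B_L.\end{cases}
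\]
For large $n$ the function $q+2\eps_n\phi$ is convex. Near the boundary of the core we have $g=q+2\eps_n$, and near $\partial B_L$ we have $g=f_n$. So $g$ is locally convex, and hence convex. Put $u=g-f_n$. Then
\[
u-v=\{g-(q+v)\}+\{q-f_n\}.
\]
On $B_L$, each term in braces is a difference of two uniformly Lipschitz convex functions and is at most $2\eps_n$ in absolute value. By \eqref{equi}, the objective at $u$ differs from the objective at $v$ by $o_P(1)$, uniformly in $v$.

For a boundary block, let $u$ be any cap function over $(1-\theta)B_L$. Consider one of its pieces $b(\lambda-s')$. The concave quadratic $\lambda-q$ is nonnegative at some point of $(1-\theta)B_L$ and negative outside that cube. Hence it is at most $-c$ on $\partial B_L$, where $c>0$ does not depend on $\lambda$ or $n$. For large $n$, the concave function $\lambda-h_n$ is therefore negative on $\partial B_L$ and is larger at an interior point than anywhere on $\partial B_L$. So it is negative outside $B_L$. Also $\lambda\le\max_{B_L}q$ on $B_L$. Thus the restriction of $u$ to $\Omega$ is convex and supported in the block.

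If we add one perturbation from each block to $f$, the result is convex. Since the supports are disjoint, the objectives add. Let $Y_B$ be the supremum of the objective over the perturbations of $B$ and the zero function, truncated at $\Lambda$. The limiting suprema have uniformly bounded second moments, so $\Lambda$ can be chosen to change their means by at most $\eps$. The claims now follow from \eqref{don} and the Poisson coupling.
\end{proof}

By Chebyshev's inequality, $a_n^{-1}\sum_B(Y_B-\E Y_B)\to0$ in probability. Combine this with \eqref{fek} and \eqref{riem}, taking $\theta$ small and $L$ large. We obtain
\begin{equation}\label{liminf}
\mathbb P\{G_n(f)/a_n\ge t\}\to1\qquad\text{for every }t<\Psi .
\end{equation}
This argument is valid even if $\Psi=\infty$, so part (i) shows that $\Psi$ is finite. The example of $f=|x|^2$ on a cube shows that $\gamma_d<\infty$, and that of $f=0$ on a ball shows that $\gamma_d'<\infty$.

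The next lemma is the main step. It says that nothing is gained, to first order, by dropping the requirement that the perturbation be supported in its block.

\begin{lemma}\label{upper}
Fix the regular sets, $\theta$, $M'$ and $\eps>0$. If $L$ is large enough, then uniformly over blocks, as $n\to\infty$,
\[
\E G(B^\circ,B)\le L^k\{\psi(H_B)+\eps\}+o(1).
\]
\end{lemma}

\begin{proof}
Write $H=H_B$ and $q=q_H$. Constants may depend on the quantities that have been fixed, but not on $L$. We will use the following consequence of Jensen's inequality. For a class of competitors that does not depend on the noise, deleting the noise terms outside the core does not increase the expected supremum of the objective.

\emph{Interior blocks.} Cover the core by at most $CL^d$ unit balls in local coordinates. For large $L$ their $8$-fold dilates lie in the block. For each ball, $m\omega^2\le C$ when $n$ is large. Lemmas~\ref{split} and~\ref{ell} give $\|G(B^\circ,B)\|_{L^2}\le CL^d$. So the event $G(B^\circ,B)>\Lambda L^d$ contributes at most $CL^d/\Lambda$ to the mean. Fix $\Lambda$ so that this is at most $\eps L^d/2$.

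Outside this event, the maximizer $u=g-f_n$ satisfies $\mu_n(u^21_{B_L})\le2\Lambda L^d$. On each unit cube away from $\partial B_L$, apply Lemma~\ref{rms} to $g$ minus a tangent plane of $q$. The conditions on the design hold for all these cubes with probability tending to one as $n\to\infty$. We find that $w=g-q$ satisfies
\[
|w|\le CL^{d/2}\quad\text{on }(1-\theta/4)B_L .
\]
Since $D^2w\ge-H$, we have $w(x+y)\ge w(x)+\nabla w(x)\cdot y-C|y|^2$ at points of differentiability. Take $y$ of length $L^{d/4}=o(L)$ in the direction of the gradient. This gives
\[
|\nabla w|\le CL^{d/4}\quad\text{almost everywhere on }(1-\theta/2)B_L .
\]

Let $\chi$ be a smooth cutoff with values in $[0,1]$ that equals one on the core and is supported in $(1-\theta/2)B_L$. We may assume that $|\nabla\chi|\le C/L$ and $|D^2\chi|\le C/L^2$. In the sense of distributions,
\[
D^2(\chi w)\ge-H-C\big(L^{d/4-1}+L^{d/2-2}\big)I\ge-(1+\delta_L)H,
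\]
where $\delta_L\to0$ because $d\le3$. So $v=\chi w/(1+\delta_L)$ belongs to $\V(H,B_L)$.

The difference $u-w=q-f_n$ is deterministic and at most $\eps_n$ in absolute value. On the event under consideration, therefore,
\begin{align*}
G(B^\circ,B)&\le W_n(w1_{B^\circ})-\tfrac12\mu_n(\chi^2w^2)+o_{L^1}(1)\\
&\le(1+\delta_L)\Big\{W_n(v1_{B^\circ})-\tfrac12\mu_n(v^2)\Big\}+o_{L^1}(1).
\end{align*}
Take the supremum over $v\in\V(H,B_L)$, which is nonnegative, and then the expectation. By Jensen's inequality, \eqref{don} and \eqref{fek}, the result is at most $(1+\delta_L)L^d\psi(H)+o(1)$. This proves the lemma for interior blocks.

\emph{Boundary blocks.} Since $f$ is uniformly continuous, its oscillation on the block tends to zero. The variables $G(B^\circ,B)\le\frac12\sum_{X_i\in B^\circ}z_i^2$ are uniformly integrable, and the same sum bounds $\frac12\|u\|_B^2$ at the maximizer. So, at the cost of an error $o(1)$, we may replace $f$ by $0$ and the sample by the Poisson process on $\Pi_H$. We drop the primes from the coordinates and call $s-q(x)$ the \emph{depth} of $(x,s)$. Distances in the variable $x$ are measured in the norm $|x|_H=(x^\top Hx)^{1/2}$.

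Fix $\vartheta\in(0,1/2)$, independent of $L$, so that the ball of radius $8\vartheta L$ about any point of $(1-\theta)B_L$ lies in the interior of $B_L$. Take $L$ so large that $\vartheta^2L^2>M'$. Let $Z$ be the set of points that have depth in $[\vartheta^2L^2,2\vartheta^2L^2]$ and whose $x$ coordinate is within $4\vartheta L$ of $(1-\theta)B_L$.

In the coordinates $(x/L,s/L^2)$, the set $Z$ is a fixed compact subset of the interior of the block, and the intensity of the process is $L^{d+1}$. Let $g$ be the maximizer, extended to a convex function on $\R^d$. With probability tending to one as $L\to\infty$, the conditions of Lemma~\ref{rms} hold with $m=cL^{d+1}$, and
\[
\|g\|_B^2\le\sum_{\xi_i\in B^\circ}z_i^2\le CL^{d-1}.
\]
The complementary event contributes $o(L^{d-1})$ to the mean, by Cauchy--Schwarz. On the good event Lemma~\ref{rms} gives
\[
|g|\le\tau:=C/L\quad\text{on }Z .
\]
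Extrapolating downward along vertical lines from depths $2\vartheta^2L^2$ and $\vartheta^2L^2$, convexity gives $g\ge-3\tau$ on the core.

Let $\xi=(x_1,s_1)$ be a sample point in the core with $g(\xi)>\tau$, and take a supporting affine function of $g-\tau$ at $\xi$. It is positive at $\xi$ and nonpositive on $Z$, which contains a point directly above $\xi$. So it has the form $b(\lambda(x)-s)$ with $b>0$, and
\[
\lambda(x_1)-q(x_1)>0,\qquad \lambda-q\le\vartheta^2L^2\ \text{ on }\{|x-x_1|_H\le4\vartheta L\}.
\]
Write $\lambda-q=(r^2-|x-x_0|_H^2)/2$. If $|x_1-x_0|_H>4\vartheta L$, then moving from $x_1$ a distance $4\vartheta L$ toward $x_0$ raises $\lambda-q$ by at least $8\vartheta^2L^2$. This contradicts the display. Hence $|x_1-x_0|_H\le4\vartheta L$, and then $r^2\le2\vartheta^2L^2$. The ball $\{\lambda\ge q\}$ contains $x_1$ and has radius $r$, so it lies in the interior of $B_L$.

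Let $v$ be the maximum of $0$ and all these supporting functions. Then $v$ is a cap function over $B_L$, and it vanishes on $\Pi_H$ outside the block. It satisfies $0\le v\le(g-\tau)_+\le|g|$ everywhere, and $v=(g-\tau)_+$ at the sample points of the core. At those points $|g-v|\le3\tau$. Therefore
\[
G(B^\circ,B)\le\langle z,v\rangle_{B^\circ}-\tfrac12\|v\|_B^2+3\tau\sum_{\xi_i\in B^\circ}|z_i|.
\]
The last term has mean $O(L^{d-2})$. Take the supremum over cap functions and then the expectation. By Jensen's inequality and \eqref{fek}, the mean of $G(B^\circ,B)$ is at most $L^{d-1}\psi(H)+o(L^{d-1})$. All the estimates are uniform in $H$ on compact sets.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}(ii)]
We show that
\begin{equation}\label{limsup}
\limsup_n\E G_n(f)/a_n\le\Psi .
\end{equation}
This suffices. Indeed, \eqref{liminf} gives $\E(\Psi-G_n/a_n)_+\to0$, and then \eqref{limsup} gives convergence in $L^1$.

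In cases (a) and (b) we may assume that $D^2f$ is positive definite almost everywhere. To see this, note that adding $\eps|x|^2$ to $f$ does not decrease $G_n$. Moreover $A(f+\eps|x|^2)\to A(f)$ by dominated convergence, since $A(f+|x|^2)$ was shown to be finite.

Let $S$ be the complement in $\Omega$ of the union of the cores, and let $\eta\in(0,1)$. By Lemma~\ref{split},
\begin{equation}\label{last}
G_n(f)\le\frac1{1-\eta}\sum_BG(B^\circ,B)+\frac1\eta\,G(S,\Omega).
\end{equation}
We claim that the parameters other than $L$ can be chosen so that $\limsup_n\E G(S,\Omega)/a_n\le\eta^2$ for all large $L$. Given the claim, \eqref{last}, Lemma~\ref{upper} and \eqref{riem} bound the left side of \eqref{limsup} by $(\Psi+C\eps)/(1-\eta)+\eta$. Letting $\eps$ and $\eta$ tend to zero proves \eqref{limsup}.

To prove the claim, we first take $M$ large in cases (b) and (c), and $M=1$ in case (a). In cases (a) and (b), let $\Omega_0$ be the union of finitely many of the closed ellipsoids $P_j$. In case (c), let $\Omega_0=\emptyset$. Lemma~\ref{split} gives
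\[
G(S,\Omega)\le2G(S\setminus\Omega_0,\Omega)+2G(S\cap\Omega_0,\Omega).
\]
Apply Lemma~\ref{rest} to $S\setminus\Omega_0$. Since $\sum e_j$ converges, suitable choices of $M$ and $\Omega_0$ make the terms in the bracket an arbitrarily small multiple of $a_n$. Fix these choices. Two terms remain.

The first is $\E G(S\cap\Omega_0,\Omega)$. Consider the lattice cubes of side $1/N$ that meet $\Omega_0$, and apply Lemma~\ref{ell} to their circumscribed balls. Here $m\asymp N^4$. By Lemma~\ref{osc}, the sum of $N^2\omega$ over all these balls is at most $CN^d$, where $C$ depends on $f$ and $\Omega_0$. The number of these cubes that meet $S$ is at most $\delta N^d$, where
\[
\delta=|\Omega_0\setminus E|+C\theta+C/L+o(1).
\]
Put $p=2d/(d+4)<1$. Lemma~\ref{split} and H\"older's inequality give
\[
\E G(S\cap\Omega_0,\Omega)\le C\sum_{\text{cubes meeting }S}\{1+(N^2\omega)^p\}\le C(\delta+\delta^{1-p})\,a_n .
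\]
We can make $\delta$ as small as we wish by the choice of $E$, $\theta$ and $L$.

The second term is $n|S\cap\{\nu\le t\}|$, with $t=M/n$. In case (a) it is $O(\log^{d-1}n)$. In the other cases $nt^{2/(d+1)}=M^{2/(d+1)}a_n$, so we need $|S\cap\{\nu\le t\}|$ to be a small multiple of $t^{2/(d+1)}$. By Lemma~\ref{wet}, the set $\{\nu\le t\}$ has thickness at most $s_t(x)$ over a point $x$ of a chart. The ratio $t^{-2/(d+1)}s_t$ has an integrable majorant, and the ratio is bounded on each $E'$. Take $M'$ large. Then, over the points of $E'$ that lie in the base of a core, the set $\{\nu\le t\}$ is contained in that core. Every other point of $\{\nu\le t\}$ lies over one of the following sets.
\begin{itemize}
\item The set where $\det D^2h=0$. Its contribution is $o(t^{2/(d+1)})$, by Lemma~\ref{wet} and dominated convergence.
\item The points in the base of a patch that lie outside $E'$ and have $\det D^2h>0$, together with a null set.
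\item The rims of the bases of the blocks, which have measure at most $C\theta$.
\item The projection, in one of the charts, of a shrinking neighborhood of the part of $\partial\Omega$ outside the open patches.
\end{itemize}
The last three sets have arbitrarily small measure for suitable choices of the patches, the sets $E'$ and $\theta$. The integrable majorant then makes their contributions small. This proves the claim.
\end{proof}

\begin{remark}
When $d=1$ the proof applies without change to equally spaced design points. The required bounds on the number of points in an interval then hold deterministically once $m$ exceeds a constant, and distinct blocks are independent. So in the setting of \eqref{chat}, $n^{4/5}R_n\to\kappa_1\sigma^{8/5}\int_0^1|f''|^{2/5}$ for every continuous convex or concave $f$.
\end{remark}

\section{Model Misspecification}

The bounds of Theorem~\ref{finite} do not require the true regression function to be convex. Suppose that $y_i=f_0(X_i)+\sigma z_i$ for some $f_0\in L^2(\Omega)$, and let $\theta^*_i=f_0(X_i)$.

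\begin{theorem}
Let $f$ be any continuous convex function for which one of the cases (a), (b), (c) applies. Let $r_n(f)$ be the corresponding upper bound in Theorem~\ref{finite}. Then
\[
\E\,\frac1n\|\hat\theta-\theta^*\|^2\le\int_\Omega(f-f_0)^2+r_n(f).
\]
\end{theorem}

\begin{proof}
We argue as in \citet{Bellec}. Let $\theta_i=f(X_i)$. Since $\hat\theta$ is the projection of $y$ onto $K_n$, we have $\|y-\hat\theta\|^2+\|\hat\theta-\theta\|^2\le\|y-\theta\|^2$. Substituting $y=\theta^*+\sigma z$ gives
\[
\|\hat\theta-\theta^*\|^2-\|\theta-\theta^*\|^2\le2\sigma\langle z,\hat\theta-\theta\rangle-\|\hat\theta-\theta\|^2\le2\sigma^2G_n(f/\sigma).
\]
Take expectations and apply Proposition~\ref{key}(i).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Bal\'azs et al.(2015)]{BGS} Bal\'azs, G., Gy\"orgy, A. and Szepesv\'ari, C. (2015). Near-optimal max-affine estimators for convex regression. \emph{AISTATS}.
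\bibitem[B\'ar\'any and Larman(1988)]{BL} B\'ar\'any, I. and Larman, D. G. (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35.
\bibitem[Bellec(2018)]{Bellec} Bellec, P. C. (2018). Sharp oracle inequalities for least squares estimators in shape restricted regression. \emph{Ann. Statist.} 46.
\bibitem[Bronshtein(1976)]{Bron} Bronshtein, E. M. (1976). $\eps$-entropy of convex sets and functions. \emph{Siberian Math. J.} 17.
\bibitem[Calka et al.(2013)]{CSY} Calka, P., Schreiber, T. and Yukich, J. E. (2013). Brownian limits, local limits and variance asymptotics for convex hulls in the ball. \emph{Ann. Probab.} 41.
\bibitem[Chatterjee(2014)]{Chat14} Chatterjee, Sourav (2014). A new perspective on least squares under convex constraint. \emph{Ann. Statist.} 42.
\bibitem[Chatterjee(2016)]{Chat16} Chatterjee, Sabyasachi (2016). An improved global risk bound in concave regression. \emph{Electron. J. Stat.} 10.
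\bibitem[Dal Maso and Modica(1986)]{DM} Dal Maso, G. and Modica, L. (1986). Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368.
\bibitem[Groeneboom et al.(2001)]{GJW} Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). Estimation of a convex function: characterizations and asymptotic theory. \emph{Ann. Statist.} 29.
\bibitem[Guntuboyina and Sen(2015)]{GS} Guntuboyina, A. and Sen, B. (2015). Global risk bounds and adaptation in univariate convex regression. \emph{Probab. Theory Related Fields} 163.
\bibitem[Han and Wellner(2016)]{HW} Han, Q. and Wellner, J. A. (2016). Multivariate convex regression: global risk bounds and adaptation. arXiv:1601.06844.
\bibitem[Hildreth(1954)]{Hildreth} Hildreth, C. (1954). Point estimates of ordinates of concave functions. \emph{J. Amer. Statist. Assoc.} 49.
\bibitem[Kur et al.(2019)]{KDR} Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.
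\bibitem[Kur et al.(2024)]{KGGS} Kur, G., Gao, F., Guntuboyina, A. and Sen, B. (2024). Convex regression in multidimensions: suboptimality of least squares estimators. \emph{Ann. Statist.} 52. arXiv:2006.02044.
\bibitem[Lim and Glynn(2012)]{LG} Lim, E. and Glynn, P. W. (2012). Consistency of multidimensional convex regression. \emph{Oper. Res.} 60.
\bibitem[Mammen(1991)]{Mammen} Mammen, E. (1991). Nonparametric regression under qualitative smoothness assumptions. \emph{Ann. Statist.} 19.
\bibitem[Meyer and Woodroofe(2000)]{MW} Meyer, M. and Woodroofe, M. (2000). On the degrees of freedom in shape-restricted regression. \emph{Ann. Statist.} 28.
\bibitem[Sch\"utt(1994)]{Schutt} Sch\"utt, C. (1994). Random polytopes and affine surface area. \emph{Math. Nachr.} 170.
\bibitem[Sch\"utt and Werner(1990)]{SW} Sch\"utt, C. and Werner, E. (1990). The convex floating body. \emph{Math. Scand.} 66.
\bibitem[Seijo and Sen(2011)]{SS} Seijo, E. and Sen, B. (2011). Nonparametric least squares estimation of a multivariate convex regression function. \emph{Ann. Statist.} 39.
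\end{thebibliography}

\appendix
\section{Appendix}

The facts below are standard in substance. Lemmas~\ref{cover} and~\ref{wet} are versions of results of \citet{BL} and \citet{SW}. We prove them in the form that we use.

\begin{lemma}\label{rms}
Let $U\subset\R^d$ be open and let $U'\subset U$ be compact. There are finitely many balls in $U$ and a constant $C$ with the following property. Suppose that each ball contains at least $m$ design points. Then every function $g$ that is convex on a convex set containing $U$ satisfies $|g|\le Cm^{-1/2}\|g\|_U$ on $U'$. If $U'$ is convex, the same bound holds for the Lipschitz constant of $g$ on $U'$.
\end{lemma}

\begin{proof}
By compactness it is enough to treat a ball $B_r$ that is small compared with its distance to $\partial U$. Choose $d+1$ small balls in $U$ such that any selection of one point from each has the concentric ball $B_{4r}$ in its convex hull. Add $B_r$ to this list. Each ball contains a point at which $|g|\le t:=m^{-1/2}\|g\|_U$. Thus $g\le t$ on $B_{4r}$, and $g(x_0)\ge-t$ for some $x_0\in B_r$. For $x\in B_{2r}$, convexity gives $g(x)\ge2g(x_0)-g(2x_0-x)\ge-3t$. A convex function bounded by $3t$ on $B_{2r}$ has Lipschitz constant at most $6t/r$ on $B_r$.
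\end{proof}

\begin{lemma}\label{osc}
Let $\varphi$ be convex on an open ball $B_{2r}\subset\R^k$, and let $\ell$ be a supporting affine function at the center. Then $\sup_{B_r}(\varphi-\ell)\le Cr^{2-k}\Delta\varphi(B_{2r})$.
\end{lemma}

\begin{proof}
The function $\varphi-\ell$ is convex, nonnegative and zero at the center. Its radial derivative at radius $t$ is therefore at least $(\varphi-\ell)/t$. By the divergence theorem, its mean over the sphere of radius $t$ is at most $Cr^{2-k}\Delta\varphi(B_{2r})$ for almost every $t\in(3r/2,2r)$. A nonnegative subharmonic function is bounded on $B_r$ by a constant times such a mean.
\end{proof}

\begin{lemma}\label{cover}
There are closed ellipsoids $P_j$, with centers $x_j$, that cover the interior of $\Omega$. The dilates $8P_j$ lie in the interior of $\Omega$ and have bounded overlap. Moreover $c\M(x)\subset P_j-x_j\subset C\M(x)$ for all $x\in8P_j$. The constants depend only on $d$.
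\end{lemma}

\begin{proof}
If $y-x\in t\M(x)$ with $t<1$, then $y+(1-t)\M(x)\subset\Omega$. By symmetry, $(1-t)\M(x)\subset\M(y)$. Using this first with $t=1/3$, and then with $t=1/2$ and the roles reversed, we get
\begin{equation}\label{slow}
y-x\in\tfrac13\M(x)\quad\Longrightarrow\quad\tfrac12\M(x)\subset\M(y)\subset2\M(x).
\end{equation}
By John's theorem there are centered ellipsoids $E_x$ with $E_x\subset\M(x)\subset\sqrt d\,E_x$. Put $\delta=1/(120\sqrt d)$. Choose a maximal family of interior points $x_j$ for which the sets $x_j+\delta E_{x_j}$ are disjoint, and let $P_j=x_j+5\sqrt d\,\delta E_{x_j}$.

For any interior point $x$, the set $x+\delta E_x$ meets some $x_j+\delta E_{x_j}$. Then \eqref{slow} gives $\M(x)\subset4\M(x_j)$, so $x-x_j\in5\delta\M(x_j)$ and $x\in P_j$. Also $8P_j\subset x_j+\frac13\M(x_j)$, so \eqref{slow} gives the stated inclusions. Finally, suppose that $y\in8P_j$. Then $x_j+\delta E_{x_j}$ lies in $y+C\M(y)$ and has volume at least $c\nu(y)$. These sets are disjoint, so the number of such $j$ is bounded.
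\end{proof}

For $d\ge2$, a \emph{chart} consists of orthonormal coordinates $(x,s)$, a ball $U\subset\R^{d-1}$, numbers $r_0,s_0>0$, and a Lipschitz convex function $h$ on the $3r_0$-neighborhood of $U$. The graph of $h$ must lie in $\partial\Omega$, and the points $(x,h(x)+s)$ with $0\le s\le2s_0$ must lie in $\Omega$. We fix finitely many charts whose points with $x\in U$ and $s\le s_0$ cover a neighborhood of $\partial\Omega$ in $\Omega$. This neighborhood contains $\{\nu\le t\}$ for small $t$.

\begin{lemma}\label{wet}
In a chart, let $s_t(x)=\sup\{s\in[0,s_0]:\nu(x,h(x)+s)\le t\}$ for $x\in U$. The functions $t^{-2/(d+1)}s_t$ have an integrable majorant that is bounded on each regular set for $h$. As $t\to0$, they tend to zero at almost every point where $\det D^2h=0$. In particular, $|\{\nu\le t\}|\le Ct^{2/(d+1)}$.

If $\Omega$ is a polytope and $d\ge1$, then $|\{\nu\le t\}|\le Ct\log^{d-1}(e/t)$ for $t\le1$.
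\end{lemma}

\begin{proof}
Let $\ell$ be a supporting affine function of $h$ at $x$, and put
\[
Y_s=\{y:|y|\le r_0,\ (h-\ell)(x\pm y)\le s/2\}.
\]
The region $\M(x,h(x)+s)$ contains every point $(y,\nabla\ell\cdot y+e)$ with $y\in Y_s$ and $|e|\le s/2$. Hence $\nu(x,h(x)+s)\ge s|Y_s|$.

Let $\mathfrak m(x)=1+\sup_{0<|y|\le r_0}(h-\ell)(x+y)/|y|^2$. This function is bounded on regular sets. The set $Y_s$ contains a ball of radius $c\sqrt{s/\mathfrak m(x)}$, so
\[
s_t(x)\le Ct^{2/(d+1)}\,\mathfrak m(x)^{\alpha}.
\]
By Lemma~\ref{osc}, $\mathfrak m-1$ is at most a constant times the Hardy--Littlewood maximal function of the finite measure $\Delta h$. The weak type $(1,1)$ inequality shows that $\mathfrak m^\alpha$ is integrable, since $\alpha<1$. If $h$ has a second order expansion at $x$ with singular Hessian, then $|Y_s|/s^{(d-1)/2}\to\infty$ as $s\to0$. Hence $s_t(x)=o(t^{2/(d+1)})$.

For a polytope, take a triangulation. Replacing $\Omega$ by one of its simplices can only decrease $\nu$. In a simplex, $\nu(x)$ is at least a constant times the product of the $d$ smallest barycentric coordinates of $x$. The set where this product is at most $Ct$ has volume $O(t\log^{d-1}(e/t))$.
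\end{proof}

\end{document}
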